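# A short proof of the fluctuation bound for random walks on polynomially mixing dynamic environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baldasso, Hilário, Kious and Teixeira proved a polynomial lower bound on the fluctuations of a one-dimensional random walk weakly coupled to a dynamic random environment. Their proof develops a Russo–Seymour–Welsh theory for the walk. We give a short proof from one observation: because trajectories do not cross, the law of $X_{m+n}$ is close to the convolution of the laws of $X_m$ and $X_n$. The proof uses neither reflection symmetry nor the FKG inequality. It gives the optimal exponent $1/2$ and a central limit theorem. A separate last section removes the weak-coupling assumption when the mixing exponent is large.

## 1. Introduction

Let $f:\mathbb Z^2\to\mathbb R$ be a random field and let $\delta\in[0,\frac12]$. Given $f$, the walk starts at $X_0=0$. From position $x$ at time $t$, it jumps to $x+1$ with probability $\frac12+\delta\operatorname{sgn}f(x,t)$, and to $x-1$ otherwise. The symbols $\mathbb P$ and $\mathbb E$ refer to the joint (annealed) law of the field and the walk.

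We use two of the hypotheses of [1].

**(T)** The law of $f$ is invariant under translations of $\mathbb Z^2$.

**(D$_\alpha$)** There is a constant $c>0$ with the following property. For every integer $r\ge2$ and every rectangle $Q=[a,a+w]\times[b,b+h]\subset\mathbb Z^2$ with $w,h\ge1$, the field $f$ can be coupled with a field $f^{Q,r}$ such that
$$\mathbb P(f^{Q,r}\ne f)\le c\,\big(wh+(w+h)r+r^2\big)\,r^{-\alpha},$$
and the restrictions of $f^{Q,r}$ to $A\subset Q$ and $B\subset\mathbb Z^2$ are independent whenever the $\ell^1$-distance between $A$ and $B$ exceeds $r$.

### Previous results

The main theorem of [1] is the following.

**Theorem A** (Baldasso, Hilário, Kious, Teixeira). *There is $\alpha>0$ such that the following holds. Suppose that $f$ satisfies (T), (D$_\alpha$) and the FKG inequality, and that its law is invariant under $(x,t)\mapsto(-x,t)$. Then there are $\delta_0,\xi>0$ such that, for $\delta\le\delta_0$,*
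$$\inf_{n\ge1}\mathbb P(|X_n|\ge n^\xi)>0 .$$

The only earlier proof I know is the original one. It introduces reflected walks and box-crossing events, proves vertical and horizontal Russo–Seymour–Welsh estimates, and bootstraps them across scales. The constants chosen there require $\alpha>10^4$ and give $\xi<10^{-4}$.

Under polynomial decoupling, a law of large numbers was proved by Blondel, Hilário and Teixeira [2]. Central limit theorems are known under structural assumptions that Theorem A does not make. For example, Avena, Blondel and Faggionato [3] treat weak coupling to Markovian environments with a spectral gap. Allasia, Baldasso, Blondel and Teixeira [4] treat polynomially mixing environments in any dimension, given an auxiliary field with a "random Markov property" that produces regeneration times.

### What is new

**Theorem 1.** *Assume (T) and (D$_\alpha$) with $\alpha>6$.*

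1. *There is $\sigma\ge0$ such that $\operatorname{Var}(X_n)/n\to\sigma^2$ and $(X_n-\mathbb EX_n)/\sqrt n$ converges in law to $\mathcal N(0,\sigma^2)$.*
2. *There is $\delta_0=\delta_0(c,\alpha)\in(0,\frac12)$ such that $\sigma>0$ whenever $\delta\le\delta_0$.*
3. *If $\sigma>0$ and $\delta<\frac12$, then $\inf_{n\ge1}\mathbb P(|X_n|\ge\sqrt n)>0$.*

Thus Theorem A holds for every $\alpha>6$ with $\xi=\frac12$, and without the FKG and reflection hypotheses. By part 1, the exponent $\frac12$ is optimal for centred walks.

**Section 2 is the whole proof of Theorem 1, and hence of Theorem A.** It uses no result of [1]. Its only outside inputs are the central limit theorem for i.i.d. variables and basic properties of the Wasserstein distance.

Section 3 proves a supplement, which is not needed for Theorem A.

**Theorem 2.** *Assume (T) and (D$_\alpha$) with $\alpha\ge10^7$. Then $\sigma>0$ for every $\delta<\frac12$.*

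For large $\alpha$, these theorems answer the questions in [1] about removing the smallness of $\delta$, dropping symmetry and FKG, and proving a central limit theorem. The threshold $10^7$ is not optimized, and I do not know whether Theorem 2 holds for all $\alpha>6$.

### Sources of the ideas

Leaving a short gap between long time blocks is Bernstein's method [5]. The non-crossing coupling of walks is standard and appears in [1, 2]. As in [1], we compare with simple random walk at one fixed scale. Conchon-Kerjan, Kious and Rodriguez [6] use a dyadic comparison with walks made of independent time blocks to study the speed. Subadditivity of the squared Wasserstein distance is a classical tool for central limit theorems; see [7, 8]. The new step is Lemma 3, which makes the comparison with independent blocks accurate below the diffusive scale.

## 2. Proof of Theorem 1

### Notation

Write $\|A\|$ for the $L^2$ norm of a real random variable $A$, and put $\bar A=A-\mathbb EA$. The Wasserstein distance $W(A,B)$ is the infimum of $\|A-B\|$ over all couplings of $A$ and $B$. It is a metric on laws with finite variance and has the following standard properties [7, Section 8].

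* **(W1)** Each of $|\mathbb EA-\mathbb EB|$, $\big|\|A\|-\|B\|\big|$ and $W(\bar A,\bar B)$ is at most $W(A,B)$.
* **(W2)** For sums of independent centred variables, $W(A+A',B+B')^2\le W(A,B)^2+W(A',B')^2$.
* **(W3)** Convergence in $W$ is equivalent to convergence in law together with convergence of second moments.

Throughout, $X'$ is an independent copy of $X$ under the annealed law, and
$$\gamma=\frac4{\alpha+2}<\frac12 .$$

### Two properties of the walk

Let $U(x,t)$, $(x,t)\in\mathbb Z^2$, be i.i.d. uniform variables on $[0,1]$, independent of the environment. A walker at $(x,t)$ steps right if $U(x,t)\le\frac12+\delta\operatorname{sgn}f(x,t)$, and left otherwise. Let $\Phi_{s,t}(x)$ be the position at time $t$ of the walker started from $x$ at time $s$, and take $X_n=\Phi_{0,n}(0)$. By (T), $\Phi_{s,s+n}(x)$ has the law of $x+X_n$.

**Monotonicity.** *If $x\le y$ and $x\equiv y \pmod 2$, then $\Phi_{s,t}(x)\le\Phi_{s,t}(y)$.*

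Indeed, two such walkers cannot exchange order without meeting, and once they meet they stay together.

**Restarting after a gap.** *Let $2\le r\le m$, and let $Y$ be an integer-valued function of $X_{m-r}$. Then*
$$d_{\mathrm{TV}}\big(\Phi_{m,m+n}(Y),\;Y+X'_n\big)\le\varepsilon:=18c\,m^2r^{-\alpha}.\tag{1}$$

To see this, apply (D$_\alpha$) with
$$Q=[-m,m]\times[0,m],\qquad A=[-m,m]\times[0,m-r-1],\qquad B=\mathbb Z\times[m,\infty).$$
The variable $Y$ depends only on $(f,U)$ in $A$, and the map $\Phi_{m,m+n}$ depends only on $(f,U)$ in $B$. Replacing $f$ by $f^{Q,r}$ makes these two objects independent, and changes them with probability at most $6cm^2r^{-\alpha}=\varepsilon/3$. Paying this error once for the joint law and once for each marginal, we find that the law of $(Y,\Phi_{m,m+n})$ is within $\varepsilon$ of the product of its marginals. Under that product, $\Phi_{m,m+n}(Y)$ has the law of $Y+X'_n$. This proves (1).

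### Approximate additivity

**Lemma 3.** *Let $K=4+12\sqrt c$. For all $m,n\ge1$,*
$$W(X_{m+n},\,X_m+X'_n)\le K(m+n)^\gamma .$$

*Proof.* Put $N=m+n$ and $r=\lceil N^\gamma\rceil$, so that $2\le r\le 2N^\gamma$. The statement is symmetric in $m$ and $n$, so assume $m\ge n$. If $r>m$, then $N^\gamma>N/2$ and the trivial bound $W\le2N$ suffices. So let $r\le m$.

The integers $X_{m-r}-r\le X_m\le X_{m-r}+r$ have the same parity. By monotonicity,
$$\Phi_{m,N}(X_{m-r}-r)\le X_N\le\Phi_{m,N}(X_{m-r}+r).$$
Put $S=X_{m-r}+X'_n$. Applying (1) to the two outer terms gives, for every $x$,
$$\mathbb P(S-r>x)-\varepsilon\le\mathbb P(X_N>x)\le\mathbb P(S+r>x)+\varepsilon.\tag{2}$$

Now realize $X_N$ and $S$ as nondecreasing functions of a single uniform variable (the quantile coupling). The three events in (2) are then nested, so
$$\mathbb P(S+r\le x<X_N)\le\varepsilon,\qquad\mathbb P(X_N\le x<S-r)\le\varepsilon .$$
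The variables $X_N$ and $S\pm r$ take values in $[-N,N]$. Summing over the integers $x\in[-N,N)$ shows that $R=(|X_N-S|-r)_+$ has mean at most $4N\varepsilon$. Since $R\le2N$,
$$\|R\|^2\le8N^2\varepsilon\le144c\,N^{4-\alpha\gamma}=144c\,N^{2\gamma}.$$
Finally, $W(X_N,S)\le r+\|R\|$ and $W(S,X_m+X'_n)\le r$. The sum of these bounds is at most $KN^\gamma$. ∎

Since $\gamma<\frac12$, these errors are summable over dyadic scales after diffusive rescaling.

**Lemma 4.** *Fix $L\ge1$, and let $T_k$ be a sum of $k$ independent copies of $\bar X_L$. With $K_1=K/(1-2^{\gamma-1/2})$,*
$$W(\bar X_{kL},T_k)\le K_1L^\gamma\sqrt k\qquad\text{for all }k\ge1 .$$

*Proof.* Let $e_k=W(\bar X_{kL},T_k)/\sqrt k$, so that $e_1=0$. If $k=i+j$ with $i,j\ge1$, then Lemma 3, (W1) and (W2) give
$$e_k\le\Big(\frac{ie_i^2+je_j^2}{k}\Big)^{1/2}+\frac{K(kL)^\gamma}{\sqrt k}\le\max(e_i,e_j)+KL^\gamma k^{\gamma-1/2}.$$
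When $2^p<k\le2^{p+1}$, we may choose $i,j\le2^p$. Hence
$$\max_{k\le2^{p+1}}e_k\le\max_{k\le2^p}e_k+KL^\gamma\,2^{p(\gamma-1/2)}.$$
Sum over $p\ge0$. ∎

### Conclusion

*Part 1.* Let $\sigma_n=\|\bar X_n\|/\sqrt n$, and let $G$ be a standard normal variable. Fix $L$ and put $k=\lfloor n/L\rfloor$. By the i.i.d. central limit theorem and (W3), $T_k/\sqrt n\to\sigma_LG$ in $W$ as $n\to\infty$. Also $|\bar X_n-\bar X_{kL}|\le2L$. Lemma 4 therefore gives
$$\limsup_{n\to\infty}W\big(\bar X_n/\sqrt n,\ \sigma_LG\big)\le K_1L^{\gamma-1/2}.\tag{3}$$
By (W1), the same bound holds for $\limsup_n|\sigma_n-\sigma_L|$. So $(\sigma_n)$ is a Cauchy sequence, and its limit $\sigma$ satisfies
$$|\sigma-\sigma_L|\le K_1L^{\gamma-1/2}\qquad\text{for all }L\ge1.\tag{4}$$
Letting $L\to\infty$ in (3) shows that $\bar X_n/\sqrt n\to\sigma G$ in $W$.

*Part 2.* Fix $L=L(c,\alpha)$ with $K_1L^{\gamma-1/2}\le\frac12$, and let $\delta\le\delta_0:=1/(4L)$. Every $L$-step path has probability at least $(\frac12-\delta)^L$. This is $(1-2\delta)^L$ times its probability under simple random walk, whose mean square distance from any fixed point at time $L$ is at least $L$. Hence
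$$\operatorname{Var}(X_L)\ge(1-2\delta)^LL\ge L/2 .$$
By (4), $\sigma\ge\frac1{\sqrt2}-\frac12>0$.

*Part 3.* Whatever the sign of $\mathbb EX_n$,
$$\mathbb P(|X_n|\ge\sqrt n)\ge\min\big\{\mathbb P(\bar X_n\ge\sqrt n),\ \mathbb P(\bar X_n\le-\sqrt n)\big\}.$$
The right side tends to $\mathbb P(\sigma G\ge1)>0$. For each $n$, the left side is at least $\mathbb P(X_n=n)\ge(\frac12-\delta)^n>0$. So its infimum over $n$ is positive.

This proves Theorem 1, and with it Theorem A. ∎

## 3. Supplement: removing the weak-coupling assumption

We prove Theorem 2. Let $\alpha\ge10^7$ and $\delta<\frac12$, and suppose for a contradiction that $\sigma=0$. Steps 1–3 refine the comparison in Lemma 3 to show that the variance is then $O(\log n)$. Step 4 shows that this is impossible when $\delta<\frac12$. Constants denoted by $C$ depend only on $c$ and $\alpha$.

Let $\mu_n=\mathbb EX_n$. By Lemma 3 and (W1), $|\mu_{m+n}-\mu_m-\mu_n|\le K(m+n)^\gamma$. The induction in Lemma 4, now with $e_k=|\mu_{kL}/k-\mu_L|$, gives $e_k\le K_1L^\gamma$. Hence
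$$\limsup_n|\mu_n/n-\mu_L/L|\le K_1L^{\gamma-1}.$$
So $v=\lim_n\mu_n/n\in[-1,1]$ exists, and $|\mu_L-vL|\le K_1L^\gamma$ for all $L$. Put
$$Z_n=X_n-vn,\qquad Z'_n=X'_n-vn,\qquad V(n)=\mathbb EZ_n^2 .$$
Since $\sigma=0$, (4) yields
$$V(n)\le2K_1^2n^{2\gamma}\le Cn^{1/4}.\tag{5}$$

In Steps 1–3 we take $n\ge2$ and $r=\lceil n^{4/\alpha}\rceil$, so that $2\le r\le n$.

### Step 1. The displacement during a gap

Let $\Gamma=Z_{n+r}-Z_n$. This need not have the law of $Z_r$, because $X_n$ depends on the environment. We claim that nevertheless
$$\mathbb E\Gamma^2\le\frac{V(n)}{3600}+1000\,V(r)+8.\tag{6}$$

For $y\in n+2\mathbb Z$, put $D(y)=\Phi_{n,n+r}(y)-y-vr$. Then $\Gamma=D(X_n)$, and each $D(y)$ has the law of $Z_r$. Define
$$H=\sum_{y\in n+2\mathbb Z}|D(y)|\;\mathbf 1\big\{|y-vn|\le121|D(y)|\big\}.$$
Taking expectations term by term gives
$$\mathbb EH\le\mathbb E\big[|Z_r|\,(121|Z_r|+1)\big]\le122\,V(r)+1 .$$

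Suppose that $|\Gamma|\ge|Z_n|/60$. The closed interval with endpoints $X_n$ and $X_n+\Gamma/2$ contains at least $|\Gamma|/4$ points $y\in n+2\mathbb Z$. Since $y+D(y)$ is nondecreasing in $y$, each of these points satisfies $|D(y)|\ge|\Gamma|/2$. Each also satisfies
$$|y-vn|\le|Z_n|+|\Gamma|/2\le121|\Gamma|/2\le121|D(y)|.$$
Thus $H\ge\Gamma^2/8$ in this case. So in all cases $\Gamma^2\le Z_n^2/3600+8H$, and (6) follows.

### Step 2. A recursion for $V$

Fix $x>0$. Let $Y$ be the smallest element of $n+r+2\mathbb Z$ with $Y\ge X_n+vr-x/10$. We have two implications:

* If $Z_n+Z'_n>x$, then $Y+X'_n-v(2n+r)>0.9x$.
* If $|\Gamma|+2\le x/10$, then $Y\le X_{n+r}$, and so $\Phi_{n+r,2n+r}(Y)\le X_{2n+r}$.

Apply (1) with $m=n+r$, for which $\varepsilon\le72c\,n^{-2}$. We obtain
$$\mathbb P(Z_n+Z'_n>x)\le\mathbb P(Z_{2n+r}>0.9x)+\mathbb P(|\Gamma|+2>x/10)+72c\,n^{-2}.$$
The same argument with left and right exchanged gives the corresponding bound for $\mathbb P(Z_n+Z'_n<-x)$.

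Add the two bounds and integrate against $2x\,dx$ over $[0,4n]$. Since $|Z_n+Z'_n|\le4n$, this gives
$$2V(n)\le\mathbb E(Z_n+Z'_n)^2\le\tfrac54V(2n+r)+200\,\mathbb E(|\Gamma|+2)^2+C .$$
By (6), the middle term on the right is at most $\frac19V(n)+4\cdot10^5\,V(r)+C$. Rearranging,
$$V(n)\le\tfrac23V(2n+r)+\Lambda V(r)+C_0,\qquad\Lambda=3\cdot10^5,\tag{7}$$
where $C_0$ does not depend on $n$.

### Step 3. The recursion forces $V(n)=O(\log n)$

For $\tau>0$, let
$$w(n)=\log n+\tau n^{1/4},\qquad M=\sup_{n\ge2}\frac{V(n)}{w(n)}.$$
By (5), $M$ is finite. As $n\to\infty$,
$$\frac{\frac23\log(2n+r)+\Lambda\log r}{\log n}\to\frac23+\frac{4\Lambda}\alpha<0.9,
\qquad
\frac{\frac23(2n+r)^{1/4}+\Lambda r^{1/4}}{n^{1/4}}\to\frac23\,2^{1/4}<0.9 .$$
So there is $n_0\ge3$, independent of $\tau$, such that $\frac23w(2n+r)+\Lambda w(r)\le0.9\,w(n)$ for all $n\ge n_0$.

For $n\ge n_0$, (7) now gives $V(n)/w(n)\le0.9M+C_0$. For $2\le n<n_0$, we have $V(n)/w(n)\le4n_0^2/\log2$. Therefore
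$$M\le\max\big(10C_0,\ 4n_0^2/\log2\big).$$
This bound does not depend on $\tau$. Letting $\tau\downarrow0$ gives $V(n)=O(\log n)$.

### Step 4. The contradiction

Fix a large $n$ and set
$$\kappa=\tfrac12-\delta>0,\qquad s=\Big(1+\max_{t\le n}V(t)\Big)^{1/2},\qquad\ell=\lceil10s\rceil .$$
By Step 3, $\ell=O(\sqrt{\log n})$.

For $0\le t\le n$, let $u_t(y)=\mathbb E[\Phi_{t,n}(y)\mid f]$. This function is nondecreasing on each parity class. By Jensen's inequality, for every fixed $y$,
$$\|u_t(y)-y-v(n-t)\|\le s .$$
Let $\mathcal F_t$ be generated by $f$ and the variables $U(\cdot,t')$ with $t'<t$. Then $u_t(X_t)=\mathbb E[X_n\mid\mathcal F_t]$ is a martingale.

Fix $t\le n-\ell$. Given $\mathcal F_t$, the position $X_{t+\ell}$ takes each of the values $X_t\pm\ell$ with probability at least $\kappa^\ell$. Hence
$$\mathbb E\big(u_{t+\ell}(X_{t+\ell})-u_t(X_t)\big)^2\ge\tfrac12\kappa^\ell\,\mathbb E\Delta^2,\qquad
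\Delta=u_{t+\ell}(X_t+\ell)-u_{t+\ell}(X_t-\ell).\tag{8}$$

Choose deterministic points $y_\pm\in t+\ell+2\mathbb Z$ within distance $1$ of $vt\pm\ell/2$. By Chebyshev's inequality, the three bounds
$$|Z_t|\le3s,\qquad|u_{t+\ell}(y_\pm)-y_\pm-v(n-t-\ell)|\le3s$$
hold together with probability at least $\frac23$. On that event $X_t-\ell\le y_-$ and $y_+\le X_t+\ell$, so
$$\Delta\ge u_{t+\ell}(y_+)-u_{t+\ell}(y_-)\ge\ell-2-6s\ge2 .$$
Thus the left side of (8) is at least $\kappa^\ell$. Summing over $t=0,\ell,2\ell,\dots$ and using orthogonality of martingale increments, we get
$$V(n)\ge\operatorname{Var}(X_n)\ge\lfloor n/\ell\rfloor\,\kappa^\ell=n^{1-o(1)}.$$
This contradicts Step 3. Hence $\sigma>0$, which proves Theorem 2. ∎
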